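# Foliations with nef anticanonical class and small singular locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal F$ be a foliation of rank $r$ on a complex projective manifold such that $-K_{\mathcal F}$ is nef. We prove that $\mathcal F$ is either regular or singular along a subvariety of dimension at least $r-1$. The case $K_{\mathcal F}\equiv 0$ settles a conjecture of Druel.

## 1. Introduction

### 1.A. Main result

Let $\mathcal F\subset T_X$ be a foliation of rank $r$ on a projective manifold $X$. If $\mathcal F$ is locally free, its singular locus is determinantal, so it is empty or has dimension at least $r-1$. In general there is no such bound: a fibration over a curve can have isolated critical points in any dimension. We show that the bound holds whenever the anticanonical class of the foliation is nef.

**1.1. Theorem.** *Let $X$ be a complex projective manifold, and let $\mathcal F$ be a foliation of rank $r$ on $X$ such that $-K_{\mathcal F}$ is nef. If $\dim \operatorname{Sing}\mathcal F\le r-2$, then $\mathcal F$ is regular.*

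We make no assumption on the type of the singularities, on the leaves, or on $K_X$. The bound is optimal for every rank and dimension (Example 5.2). In the numerically trivial case we obtain the statement conjectured by Druel [Dru17b, Conj. 7.5]:

**1.2. Corollary.** *Let $\mathcal F$ be a foliation of codimension $q$ on a complex projective manifold such that $K_{\mathcal F}\equiv 0$. If $\mathcal F$ is not regular, its singular locus has a component of codimension at most $q+1$.*

A non-zero holomorphic $r$-vector field that is decomposable and integrable at a general point either vanishes on a divisor or defines a foliation with trivial canonical bundle. Hence:

**1.3. Corollary.** *If such an $r$-vector field on a projective manifold has a zero, it vanishes along a subvariety of dimension at least $r-1$.*

### 1.B. Background and strategy of proof

Druel's conjecture is a foliated counterpart of the conjectures of Bondal and Beauville on the degeneracy loci of Poisson structures [Bea11, Conj. 5]. He studied it by Mori theory in codimension at most two [Dru17b]. For Fano manifolds it follows from Bott's vanishing theorem, cf. [Dru17b, Lemma 3.6].

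In arbitrary codimension, regularity was known under additional global assumptions. Loray, Pereira and Touzet proved that a foliation with $K_{\mathcal F}\equiv0$ is regular if $K_X$ is pseudoeffective or if there is a compact leaf [LPT18, Sect. 5]. Ou extended the second result to the case where $-K_{\mathcal F}$ is nef [Ou21, Cor. 1.2]. Druel, Pereira, Pym and Touzet showed that the cohomological role of a compact leaf can be played by a suitable closed positive current, even in the presence of a small singular locus [DPPT24, Sect. 3], [DPPT26, Sect. 3]. The difficulty is that neither a compact leaf nor such a current is given. We treat the algebraic and the transcendental directions of $\mathcal F$ separately.

For the algebraic directions we prove that a general algebraic subleaf avoids a small singular locus (Proposition 3.3). We extend the graph of the foliation across the singular locus by Rothstein's theorem, and then compute a residue of the Bott connection. The graph is the one used in the algebraicity criteria of [Bos01, BM16], and the extension principle has a formal analogue in [Fal80]. In codimension one the conclusion also follows from Malgrange's theorem [Mal76]. This step produces compact leaves for the algebraic part of $\mathcal F$, and results of Druel and Ou reduce the problem to a purely transcendental foliation with $K_{\mathcal F}\equiv 0$.

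For that case we prove a more precise statement. We call a regular point $x$ of $\mathcal F$ *transcendental* if no algebraic curve has a branch at $x$ contained in the local leaf through $x$.

**1.4. Theorem.** *Let $\mathcal F$ be a foliation of rank $r$ on a complex projective manifold such that $K_{\mathcal F}\equiv 0$. Let $Z$ be the Zariski closure of a leaf containing a transcendental point. If $\dim (Z\cap \operatorname{Sing}\mathcal F)\le r-2$, then $\mathcal F$ is regular.*

Transcendence gives weights on the leaf with a logarithmic pole and an arbitrarily small loss of positivity. The dimension count behind this goes back to [Bos01, BM16]. With these weights we construct sections of a fixed ample line bundle on the leaf that are in $L^p$ for arbitrarily small $p$. The iteration is modelled on the $L^{2/m}$ extension theorem of Berndtsson and Păun [BP10]. On the other hand, if $\mathcal F$ is singular, Hodge theory shows that the volume form of the leaf has a bounded primitive. As in [Gro91], a bounded primitive gives a spectral gap, and this gap is incompatible with the existence of our sections.

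## 2. Notation and basic facts

All varieties are defined over $\mathbb C$, and $\dim\emptyset=-1$. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Thus a non-zero section $s$ of a Hermitian line bundle with curvature form $\omega$ satisfies $dd^c\log|s|^2\ge-\omega$.

### 2.A. Foliations

Let $X$ be a projective manifold of dimension $n$. A *foliation* is a saturated subsheaf $\mathcal F\subset T_X$ that is closed under the Lie bracket. We denote by $r$ its rank, by $q=n-r$ its codimension, and by $K_{\mathcal F}=\det\mathcal F^*$ its canonical bundle. The cases $r=0$ and $r=n$ of our theorems are trivial.

The *singular locus* $S=\operatorname{Sing}\mathcal F$ is the set where $\mathcal F$ is not a subbundle, and $\mathcal F$ is *regular* if $S=\emptyset$. Leaves are taken in $X\setminus S$ and carry their manifold topology. They are complete for the metric induced by any complete metric on $X\setminus S$.

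The inclusion $\mathcal F\subset T_X$ induces a morphism
$$v:\Omega_X^r\to K_{\mathcal F}$$
whose zero set is $S$. On a leaf $L$ we have $K_{\mathcal F}|_L=K_L$, and $v$ is the restriction of forms. Contracting $v$ with a local volume form gives a local holomorphic $q$-form $\nu$ that defines $\mathcal F$ and has zero set $S$.

Near a regular point we can write $\nu=g\,df_1\wedge\dots\wedge df_q$, where the $f_i$ are first integrals and $g$ is a unit. Changing the $f_i$ multiplies $g$ by a function that is constant on local leaves. Hence
$$\eta=(d\log g)|_{\text{leaf}}\tag{1}$$
is a well-defined closed holomorphic $1$-form on the leaves in the domain of $\nu$. It is the form of the Bott connection in the frame $\nu$.

### 2.B. The algebraic part

A foliation is *purely transcendental* if no positive-dimensional subvariety through a very general point is tangent to it. In this case very general points are transcendental.

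Every foliation can be written as $\mathcal F=\varphi^{-1}\mathcal F_Y$, where $\varphi:X\dashrightarrow Y$ is dominant with connected general fibre and $\mathcal F_Y$ is purely transcendental [LPT18, Sect. 2.3]. The foliation $\mathcal G\subset \mathcal F$ defined by $\varphi$ is the *algebraic part* of $\mathcal F$. We will use the following results.

**2.1. Theorem.** *Let $X$ be a projective manifold.*

1. *A purely transcendental foliation on $X$ has pseudoeffective canonical class.*
2. *Let $\mathcal G$ be an algebraically integrable foliation on $X$ whose general leaf $P$ is compact. If $M$ is a nef divisor such that $K_P+M|_P$ is pseudoeffective, then $K_{\mathcal G}+M$ is pseudoeffective.*

The first statement follows from the algebraicity criterion [CP19, Thm. 1.1]. The second follows from [CP19, Thm. 3.4], see also [Dru17a, Prop. 4.1]: apply it to a general boundary $\Delta\sim_{\mathbb Q}M+\varepsilon A$ with $A$ ample, and let $\varepsilon\to0$.

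**2.2. Theorem.** *Let $\mathcal G$ be an algebraically integrable foliation with a compact leaf on a projective manifold $X$.*

1. [Ou21, Thm. 1.1, Cor. 1.2] *If $-K_{\mathcal G}$ is nef, then $\mathcal G$ is regular. Moreover $\mathcal G=f^{-1}\mathcal G_1$, where $f:X\to X_1$ is a locally trivial fibration and $K_{\mathcal G_1}\equiv0$.*
2. [Dru17a, Prop. 6.6], [Dru21, Thm. 1.5] *If $K_{\mathcal G}\equiv 0$, there is a finite étale cover $B\times Q\to X$ on which $\mathcal G$ becomes the foliation defined by the projection to $B$.*

**2.3. Remark.** In the situation of (1), we can apply (2) to $\mathcal G_1$ and make the corresponding base change. We obtain a finite étale cover $X'\to X$ and a smooth fibration $X'\to B$ onto a projective manifold such that $\mathcal G$ pulls back to $T_{X'/B}$.

### 2.C. Analytic tools

Denote by $\mathbb D^N_b\subset\mathbb C^N$ the polydisc of radius $b$.

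**2.4. Theorem** (Rothstein, see [Siu74, Ch. 2]). *Let $D\subset\mathbb C^m$ be a polydisc, and let $0<a<b$. Every closed analytic subset of $D\times(\mathbb D^N_b\setminus\overline{\mathbb D}{}^N_a)$ of pure dimension $d\ge m+2$ extends to a closed analytic subset of $D\times\mathbb D^N_b$ of pure dimension $d$.*

**2.5. Theorem** [Dem82, Thm. 5.1]. *Let $(M,\omega)$ be a Kähler manifold of dimension $r$ that admits some complete Kähler metric. Let $E$ be a line bundle with a singular Hermitian metric whose curvature current is at least $\delta\omega$ for some $\delta>0$. Then every $\bar\partial$-closed $E$-valued $(r,1)$-form of class $L^2$ equals $\bar\partial u$ for an $E$-valued $(r,0)$-form $u$ of class $L^2$.*

## 3. Leaves near a small singular locus

In this section $\mathcal F$ is a foliation of rank $r$ on a projective manifold $X$ such that $S\ne\emptyset$ and $\dim S\le r-2$. No assumption is made on $K_{\mathcal F}$.

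### 3.A. Extension of the leaves

Fix a point of $S$ and a coordinate chart centred at this point.

**3.1. Lemma.** *There are arbitrarily small polydiscs $U$ and $W$ centred at $0\in\mathbb C^n$ with the following property. For almost every $x\in U\setminus S$, the germ at $x$ of the local leaf is contained in an irreducible closed analytic subset $\Lambda_x\subset x+W$ of dimension $r$. Moreover $\Lambda_x\setminus S$ is a manifold tangent to $\mathcal F$.*

*Proof.* Choose linear coordinates $\mathbb C^n=\mathbb C^{r-2}\times\mathbb C^{q+2}$ such that $0$ is isolated in $S\cap(\{0\}\times\mathbb C^{q+2})$. For small $b>0$ set
$$R=\mathbb D_b^{q+2}\setminus\overline{\mathbb D}{}^{q+2}_{b/2}.$$
If $D\subset\mathbb C^{r-2}$ is a sufficiently small polydisc, the compact set $\overline D\times\overline R$ is disjoint from $S$. Put $U=D\times\mathbb D_b^{q+2}$.

Near a regular point, let $f$ be a submersion defining $\mathcal F$. The equation
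$$f(x+w)=f(x)$$
defines a germ of submanifold of dimension $n+r$ along $\{w=0\}$, which does not depend on $f$. These germs glue to a germ $\mathfrak G$ along $\{x\notin S,\ w=0\}$, the graph of $\mathcal F$. By compactness there is a polydisc $W$ such that $\mathfrak G$ is represented by a closed submanifold of $(D\times R)\times W$.

We view $D\times W$ as a parameter space. It has dimension $n+r-2$, so Theorem 2.4 extends this submanifold to a closed analytic set
$$\Gamma\subset U\times W$$
of pure dimension $n+r$. Since $U\setminus S$ is connected, the identity principle shows that $\Gamma$ contains the germ of $\mathfrak G$ at $(x,0)$ for every $x\in U\setminus S$.

By Sard's theorem, applied to a stratification of $\Gamma$, the fibre $\Gamma_x\subset W$ has dimension at most $r$ for almost every $x$. For such $x\notin S$, let $\Lambda_x$ be an irreducible component of $x+\Gamma_x$ containing the germ of the local leaf. It has dimension $r$. The connected manifold $(\Lambda_x)_{\rm reg}\setminus S$ is tangent to $\mathcal F$ on an open subset, hence everywhere. Thus every local branch of $\Lambda_x\setminus S$ is a local leaf. Distinct local leaves are disjoint, so $\Lambda_x\setminus S$ is smooth. ∎

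### 3.B. A residue computation

The next lemma is a standard consequence of the negativity of exceptional divisors.

**3.2. Lemma.** *Let $\Lambda$ be an irreducible complex space, and let $\Sigma\subset\Lambda$ be an analytic subset of codimension at least two such that $\Lambda\setminus\Sigma$ is smooth. Let $\eta$ be a closed holomorphic $1$-form on $\Lambda\setminus\Sigma$. If $\gamma:\mathbb D\to\Lambda$ is holomorphic and $\gamma^{-1}(\Sigma)=\{0\}$, then $\operatorname{Res}_0\gamma^*\eta=0$.*

*Proof.* The statement is local near $\gamma(0)$. Take a projective resolution $\pi:\widetilde\Lambda\to\Lambda$ that is an isomorphism over $\Lambda\setminus\Sigma$ and such that $\pi^{-1}(\Sigma)=\bigcup E_i$ is a simple normal crossing divisor. Let $2\pi i\lambda_i$ be the period of $\eta$ on a small loop around $E_i$. The Gysin sequence gives
$$\sum\lambda_i\,c_1(E_i)=0\quad\text{in } H^2(\widetilde\Lambda,\mathbb C).$$
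The real and imaginary parts of $\sum\lambda_iE_i$ are therefore $\pi$-exceptional and numerically $\pi$-trivial. By the negativity lemma, applied over the normalisation of $\Lambda$, all the $\lambda_i$ vanish. If $\widetilde\gamma$ is the lift of $\gamma$, the residue in question is $\sum\lambda_i\operatorname{ord}_0\widetilde\gamma^*E_i=0$. ∎

**3.3. Proposition.** *Let $\mathcal G\subset\mathcal F$ be an algebraically integrable subfoliation. Then the closure of a general leaf of $\mathcal G$ is disjoint from $S$.*

*Proof.* Let $\mu:\widetilde X\to X$ be a birational morphism from a projective manifold such that $\mathcal G$ is induced by a fibration $p:\widetilde X\to Y$ and $\mu^{-1}(S)$ is a divisor. Suppose that the statement fails. Then a component $E$ of $\mu^{-1}(S)$ dominates $Y$.

Near a general point of $E$ we choose coordinates $(t,u)\in\mathbb D\times\mathbb D^{n-1}$ such that $\mu^{-1}(S)=\{t=0\}$ and $p$ depends only on $u$. The discs
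$$\gamma_u(t)=\mu(t,u)$$
are tangent to $\mathcal F$ and meet $S$ exactly for $t=0$. Apply Lemma 3.1 at $\mu(0,0)$, inside a chart on which $\mathcal F$ is defined by a $q$-form $\nu$. After shrinking and rescaling $\mathbb D\times\mathbb D^{n-1}$, its image is contained in $U$ and the difference of any two points of the image lies in $W$.

Locally on $\{t\neq0\}$ we have
$$\mu^*\nu=(g\circ\mu)\,d(f_1\circ\mu)\wedge\dots\wedge d(f_q\circ\mu),$$
and the functions $f_i\circ\mu$ do not depend on $t$. Let $c(t,u)$ be a coefficient of $\mu^*\nu$ that is not identically zero. Locally on $\{t\ne0\}$ it is the product of $g\circ\mu$ and a function of $u$. So if $c(\cdot,u)\not\equiv0$, the form $\eta$ defined in (1) satisfies
$$\gamma_u^*\eta=d\log c(\cdot,u).$$
The function $c$ is holomorphic on the whole polydisc, and $c(0,u)=0$ because $\nu$ vanishes on $S$. Hence
$$\operatorname{Res}_0\gamma_u^*\eta\ge1.\tag{2}$$

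Now choose $(t_0,u_0)$ such that $t_0\ne0$, $c(t_0,u_0)\ne0$, and $x=\mu(t_0,u_0)$ satisfies the conclusion of Lemma 3.1. This is possible since $\mu$ is birational. By the identity principle the whole disc $\gamma_{u_0}$ lies in $\Lambda_x$. The set $\Lambda_x\cap S$ has codimension at least two in $\Lambda_x$, and $\eta$ is a closed holomorphic form on its complement. Thus Lemma 3.2 contradicts (2). ∎

## 4. Transcendental leaves

In this section $\mathcal F$ is a foliation of rank $r>0$ on a projective manifold $X$, and $L$ is the leaf through a transcendental point $x$. We fix an ample line bundle $A$ with a smooth Hermitian metric whose curvature form $\omega$ is Kähler. We denote by $z$ local coordinates on $L$ centred at $x$.

### 4.A. Weights with a logarithmic pole

**4.1. Lemma.** *For every $\varepsilon>0$ there is a function $\psi$ on $L$, bounded above and smooth outside $x$, such that*
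$$dd^c\psi\ge-\varepsilon\omega,\qquad \psi=\log|z|^2+O(1)\ \text{ near } x.$$

*Proof.* Let $\mathfrak m\subset\mathcal O^{\rm an}_{X,x}$ be the maximal ideal and $I$ the ideal of the local leaf. The ideal $\mathfrak a_N=I+\mathfrak m^N$ is $\mathfrak m$-primary, so it defines an algebraic ideal sheaf cosupported at $x$.

For an irreducible curve $C\subset X$, let $o_N(C)$ be the sum of the vanishing orders of $\mathfrak a_N$ on the normalised branches of $C$ at $x$. On each branch this order is $\min(\operatorname{ord}I,\,N\operatorname{ord}\mathfrak m)$. Therefore
$$\frac{o_k(C)}k\ge\frac{o_N(C)}N\qquad\text{for }k\le N.\tag{3}$$
Fix an integer $c\ge2/\varepsilon$. We claim that for $N\gg0$ we have
$$o_N(C)\le\frac Nc\,A\cdot C\qquad\text{for every curve }C\subset X.\tag{4}$$

Assume the claim for the moment. Let $b:X_N\to X$ be the blow-up of $\mathfrak a_N$, with exceptional Cartier divisor $E$. By (4) and the relative ampleness of $-E$, the divisor $\frac Ncb^*A-E$ is nef. Since $tb^*A-E$ is ample for $t\gg0$, the divisor $\frac{2N}cb^*A-E$ is ample. For sufficiently large and divisible $m$ we thus find sections $s_i\in H^0(X,A^{2mN/c})$ that generate the ideal $\mathcal O(-mE)$ on $X_N$. They have no common zero outside $x$, and on the local leaf $\sum|s_i|^2$ is comparable to $|z|^{2mN}$. The function
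$$\psi=\frac1{mN}\log\sum|s_i|^2$$
has the required properties.

*Proof of the claim.* Otherwise there are integers $N_i\to\infty$ and curves $C_i$ violating (4) for $N=N_i$. Let $Y\subset X$ be minimal among the Zariski closed sets that contain $C_i$ for infinitely many $i$. Then $Y$ is irreducible, contains $x$, and has dimension $d\geq1$.

No branch of $Y$ at $x$ lies in the local leaf, since cutting by hyperplanes would give an algebraic curve with the same property. Hence the ring $\mathcal O^{\rm an}_{Y,x}/I\mathcal O^{\rm an}_{Y,x}$ has dimension at most $d-1$, and
$$\operatorname{length}\,(\mathcal O_{Y,x}/\mathfrak a_k\mathcal O_{Y,x})=O(k^{d-1}).$$
On the other hand $h^0(Y,A^j)$ grows like $j^d$. So for $j\gg0$ and $k=cj$ there is a non-zero section $s\in H^0(Y,A^j)$ whose germ at $x$ lies in $\mathfrak a_k\mathcal O_{Y,x}$. If $C_i\subset Y$ and $N_i\ge k$, then (3) gives
$$o_k(C_i)\ge\frac k{N_i}\,o_{N_i}(C_i)>jA\cdot C_i.$$
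Thus $s$ vanishes on all these curves, which contradicts the minimality of $Y$. ∎

### 4.B. Sections with small integrability exponent

For the rest of this section we assume that $K_{\mathcal F}\equiv0$, and we equip $K_{\mathcal F}$ with a flat Hermitian metric. Let $|v|$ be the norm of $v$ with respect to this metric and $\omega$. We set
$$dV=|v|^{-2}\,\omega^r|_L.$$
Up to a constant this is $i^{r^2}\Omega\wedge\overline\Omega$, where $\Omega$ is a local section of $K_{\mathcal F}|_L=K_L$ of norm one for the flat metric. A section $s$ of $A|_L$ can be viewed as an $(r,0)$-form with values in $A\otimes K_{\mathcal F}^{-1}$. Up to a constant, the squared $L^2$ norm of this form is $\int_L|s|^2dV$.

**4.2. Lemma.** *Let $\phi$ be a quasi-plurisubharmonic function on $L$ that is bounded near $x$ and satisfies $dd^c\phi\ge-(1-\delta)\omega$ for some $\delta>0$. Then there is a section $s\in H^0(L,A)$ such that*
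$$s(x)\ne0,\qquad\int_L|s|^2e^{-\phi}\,dV<\infty.$$

*Proof.* Let $H\subset X$ be an ample divisor that contains $S$ but not $x$. The affine manifold $X\setminus H$ has a complete Kähler metric, hence so has its leaf $L\setminus H$.

Take $\psi$ as in Lemma 4.1 with $\varepsilon=\delta/(2r)$. The metric of $A\otimes K_{\mathcal F}^{-1}$, multiplied by $e^{-\phi-r\psi}$, has curvature at least $\frac\delta2\omega$ on $L$. Let $e$ be a local frame of $A$ at $x$. Let $\chi$ be a cut-off function on $L$ that equals one near $x$ and has sufficiently small support. The form $\bar\partial(\chi e)$ vanishes near $x$, so it is $L^2$ for this metric. By Theorem 2.5 there is a section $u$ on $L\setminus H$ such that
$$\bar\partial u=\bar\partial(\chi e),\qquad\int|u|^2e^{-\phi-r\psi}\,dV<\infty.$$
Near $x$ the section $u$ is holomorphic and $e^{-r\psi}$ is not integrable, so $u(x)=0$. Put $s=\chi e-u$. Since $\psi$ is bounded above, $s$ satisfies the required estimate. Since $\phi$ is locally bounded above, $s$ is locally $L^2$ on $L$, so it extends holomorphically across $L\cap H$. ∎

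**4.3. Proposition.** *For every integer $k\ge2$ there is a section $s_k\in H^0(L,A)$ such that*
$$s_k(x)\ne0,\qquad\int_L|s_k|^{4/k}\,dV<\infty.$$

*Proof.* For $k=2$ apply Lemma 4.2 with $\phi=0$. Given $s_k$, apply it with $\phi=(1-\frac1k)\log|s_k|^2$ and $\delta=\frac1k$, and call the resulting section $s_{k+1}$. By Hölder's inequality,
$$\int_L|s_{k+1}|^{\frac4{k+1}}dV\le\left(\int_L|s_{k+1}|^2\,|s_k|^{-2+\frac2k}\,dV\right)^{\frac2{k+1}}\left(\int_L|s_k|^{\frac4k}\,dV\right)^{\frac{k-1}{k+1}}<\infty.$$
This completes the induction. ∎

### 4.C. A Poincaré inequality

We view $(r,j)$-forms on $X$ as $(0,j)$-forms with values in $\Omega^r_X$. The morphism $v$ sends them to $(0,j)$-forms with values in $K_{\mathcal F}$, and it commutes with $\bar\partial$. The use of Hodge symmetry in the next lemma comes from [LPT18, Sect. 5], see also [DPPT24].

**4.4. Lemma.** *If $S\ne\emptyset$, the form $v(\omega^r)$ is $\bar\partial$-exact.*

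*Proof.* The form is $\bar\partial$-closed, so we have to show that it is orthogonal to the harmonic forms. Since $K_{\mathcal F}$ is unitary flat, these are the conjugates $\overline\Omega$ of the sections $\Omega\in H^0(X,\Omega_X^r\otimes K_{\mathcal F}^{-1})$. A computation in an orthonormal frame shows that the pointwise scalar product $\langle v(\omega^r),\overline\Omega\rangle$ is a constant multiple of $v(\Omega)$. This is a holomorphic function on $X$ that vanishes on $S$, so it is zero. ∎

**4.5. Proposition.** *Let $Z$ be the Zariski closure of $L$. Suppose that $S\neq\emptyset$ and $\dim(Z\cap S)\le r-2$. Then there is a constant $C$ such that*
$$\int_Lf^2\,\omega^r\le C\int_L|df|^2_\omega\,\omega^r\tag{5}$$
*for every real Lipschitz function $f$ with compact support in $L$.*

*Proof.* By Lemma 4.4 we have $v(\omega^r)=\bar\partial\gamma$, where $\gamma$ is a smooth $(0,r-1)$-form with values in $K_{\mathcal F}$. We first modify $\gamma$ near $T=Z\cap S$. Nothing has to be done if $T$ is empty.

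If $T\ne\emptyset$, then $r\ge2$ and there are ample divisors $H_1,\dots,H_{r-1}$ such that $T\cap H_1\cap\dots\cap H_{r-1}=\emptyset$. The neighbourhood $V=\bigcup(X\setminus H_i)$ of $T$ is a union of $r-1$ Stein open sets, so its coherent cohomology vanishes in degrees at least $r-1$. On $V$ we can therefore solve successively
$$\omega^r=\bar\partial\beta,\qquad\gamma-v(\beta)=\bar\partial\tau.$$
Let $\rho$ be a smooth function with compact support in $V$ that equals one near $T$. Replacing $\gamma$ by $\gamma-\bar\partial(\rho\tau)$, we may assume that $\gamma=v(\beta)$ near $T$.

Since $K_{\mathcal F}|_L=K_L$, the restriction of $\gamma$ to $L$ is an $(r,r-1)$-form $\Psi$ on $L$, and
$$d\Psi=\bar\partial\Psi=\omega^r|_L.$$
This form is bounded with respect to $\omega$. Indeed, near $T$ it is the restriction of the smooth form $\beta$. On the rest of $Z$ the function $|v|$ is bounded below, and $|\Psi|_\omega$ is at most a constant times $|\gamma|/|v|$.

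By Stokes' theorem we obtain
$$\int_Lf^2\,\omega^r=-2\int_Lf\,df\wedge\Psi,$$
and (5) follows from the Cauchy–Schwarz inequality. ∎

## 5. Proofs of the main results

*Proof of Theorem 1.4.* We keep the notation of Section 4 and suppose that $S\ne\emptyset$. Let $C$ be the constant of Proposition 4.5, and let $s_k$ be as in Proposition 4.3. For $\delta>0$ set
$$w_\delta=(|s_k|^2+\delta)^{1/k}.$$
This is a smooth positive function on $L$ with $dd^c\log w_\delta\ge-\omega/k$. Taking the trace, we obtain $\Delta w_\delta\ge-\frac ckw_\delta$. Here $\Delta=\operatorname{div}\operatorname{grad}$ is the Laplacian of $(L,\omega)$, and $c$ depends only on $r$.

For a compactly supported Lipschitz function $\chi$, integration by parts gives
$$\begin{aligned}\int_L|d(\chi w_\delta)|^2\omega^r&=\int_Lw_\delta^2|d\chi|^2\omega^r-\int_L\chi^2w_\delta\,\Delta w_\delta\,\omega^r\\&\le\int_Lw_\delta^2|d\chi|^2\omega^r+\frac ck\int_L\chi^2w_\delta^2\,\omega^r.\end{aligned}$$
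Fix $k\ge\max(2,2cC)$. We apply (5) to $\chi w_\delta$, absorb the last term, and let $\delta\to0$. This yields
$$\int_L\chi^2|s_k|^{4/k}\,\omega^r\le2C\int_L|s_k|^{4/k}\,|d\chi|^2_\omega\,\omega^r.\tag{6}$$

The function $|v|$ is bounded by a multiple of the distance to $S$. Hence the Hermitian metric $|v|^{-2}\omega$ is complete on $X\setminus S$, and therefore on $L$. Using its distance function we find compactly supported Lipschitz functions $0\le\chi_j\le1$ on $L$ that converge pointwise to $1$ and satisfy
$$|d\chi_j|_\omega\le\frac1{j\,|v|}.$$
For $\chi=\chi_j$ the right hand side of (6) is at most
$$\frac{2C}{j^2}\int_L|s_k|^{4/k}\,dV,$$
which tends to zero by Proposition 4.3. Fatou's lemma gives $s_k=0$, contradicting $s_k(x)\ne0$. ∎

The following statement is known for regular foliations and for foliations with a compact leaf [Ou21, Thm. 1.3], where it is deduced from work of Druel. Proposition 3.3 allows us to argue in the same way in our setting.

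**5.1. Proposition.** *In the situation of Theorem 1.1, let $\mathcal G$ be the algebraic part of $\mathcal F$. Then a general leaf of $\mathcal G$ is compact, and $K_{\mathcal G}\equiv K_{\mathcal F}$.*

*Proof.* If $\mathcal G=0$, then $K_{\mathcal F}$ is pseudoeffective by Theorem 2.1(1). Since $-K_{\mathcal F}$ is nef, we get $K_{\mathcal F}\equiv 0$. From now on assume $\mathcal G\ne0$.

Let $p:U\to Y$ be the normalised family of leaves of $\mathcal G$, and let $e:U\to X$ be the evaluation morphism [AD13, Lemma 3.2]. Then $p$ is equidimensional, and $e$ is birational and finite on the fibres of $p$. Write $P_y=e(p^{-1}(y))$, and let $\mathcal F_Y$ be the purely transcendental foliation induced on $Y$. By Proposition 3.3 there is a dense open set $Y_0\subset Y$ such that for $y\in Y_0$ the set $P_y$ is irreducible, tangent to $\mathcal F$, and disjoint from $S$. In particular it is contained in a single leaf of $\mathcal F$.

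*Step 1. A general leaf of $\mathcal G$ is compact.* It suffices to show that the exceptional locus of $e$ does not dominate $Y$. Suppose that it does, and let $y\in Y_0$ be very general. By Zariski's main theorem there is a curve $C\subset U$ that meets $p^{-1}(y)$ and is contracted by $e$ to a point $x\in X\setminus S$. Its image $p(C)$ is a curve through $y$.

For every $y'\in p(C)\cap Y_0$ the variety $P_{y'}$ contains $x$, so it lies in the leaf of $\mathcal F$ through $x$. A local first integral takes only countably many values on a leaf. Hence the variety swept out by the $P_{y'}$ is tangent to $\mathcal F$, and $p(C)$ is tangent to $\mathcal F_Y$. This is impossible, since $\mathcal F_Y$ is purely transcendental.

*Step 2. The class $K_{\mathcal G}-K_{\mathcal F}$ is pseudoeffective.* By Step 1 the map $X\dashrightarrow Y$ is a smooth proper morphism near a general leaf $P$ of $\mathcal G$. There $\mathcal F/\mathcal G$ is the pull-back of $\mathcal F_Y$, so $K_{\mathcal F}|_P\simeq K_P$. We conclude by Theorem 2.1(2) with $M=-K_{\mathcal F}$.

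*Step 3. The class $K_{\mathcal F}-K_{\mathcal G}$ is pseudoeffective.* Take resolutions $\widetilde Y\to Y$ and $\widetilde X\to U\times_Y\widetilde Y$, the second one of the main component. Denote the induced maps by $g:\widetilde X\to\widetilde Y$ and $\mu:\widetilde X\to X$. Since $p$ is equidimensional, every divisor whose image in $\widetilde Y$ has codimension at least two is $\mu$-exceptional.

Let $\mathcal F_{\widetilde Y}$ be the induced foliation on $\widetilde Y$. Outside a subset of codimension at least two in $X$, the tangent map of $g$ gives a generically bijective morphism of vector bundles $\mathcal F/\mathcal G\to g^*\mathcal F_{\widetilde Y}$. Taking determinants we obtain
$$K_{\mathcal F}-K_{\mathcal G}\sim\mu_*g^*K_{\mathcal F_{\widetilde Y}}+R$$
with $R$ effective. The right hand side is pseudoeffective by Theorem 2.1(1).

Steps 2 and 3 together give $K_{\mathcal G}\equiv K_{\mathcal F}$. ∎

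*Proof of Theorem 1.1.* By Proposition 5.1 the algebraic part $\mathcal G$ has a compact leaf, and $-K_{\mathcal G}\equiv-K_{\mathcal F}$ is nef. The hypotheses, the conclusion and the formation of the algebraic part are compatible with finite étale covers. By Remark 2.3 we may therefore assume that $\mathcal G=T_{X/B}$ for a smooth fibration $f:X\to B$ onto a projective manifold. If $\mathcal G=0$ we take $f$ to be the identity.

Then $\mathcal F=f^{-1}\mathcal H$ for a purely transcendental foliation $\mathcal H$ on $B$. Since $f$ is smooth, we have
$$\operatorname{Sing}\mathcal F=f^{-1}(\operatorname{Sing}\mathcal H),\qquad f^*K_{\mathcal H}\sim K_{\mathcal F}-K_{\mathcal G}\equiv0.$$
In particular $K_{\mathcal H}\equiv0$. Suppose that $\mathcal H$ is not regular. Then it has positive rank, and
$$\dim\operatorname{Sing}\mathcal H\le r-2-\operatorname{rk}\mathcal G=\operatorname{rk}\mathcal H-2.$$
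A very general point of $B$ is transcendental for $\mathcal H$, so Theorem 1.4 gives a contradiction. Hence $\mathcal H$ is regular, and so is $\mathcal F$. ∎

We end by showing that the dimension bound cannot be improved.

**5.2. Example.** Let $0<r<n$. A general $r$-dimensional space of diagonal vector fields on $\mathbb P^n$ generates a foliation $\mathcal F\simeq\mathcal O_{\mathbb P^n}^{\oplus r}$. It has $K_{\mathcal F}\sim0$, and its singular locus is the union of the coordinate subspaces of dimension $r-1$. Likewise, the foliation defined by a linear projection $\mathbb P^n\dashrightarrow\mathbb P^{n-r}$ has ample anticanonical class, and its singular locus is the centre $\mathbb P^{r-1}$ of the projection.

## References

[AD13] C. Araujo, S. Druel, *On Fano foliations*, Adv. Math. 238 (2013), 70–118.

[Bea11] A. Beauville, *Holomorphic symplectic geometry: a problem list*, in: Complex and Differential Geometry, Springer, 2011.

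[BM16] F. Bogomolov, M. McQuillan, *Rational curves on foliated varieties*, in: Foliation Theory in Algebraic Geometry, Springer, 2016.

[Bos01] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001), 161–221.

[BP10] B. Berndtsson, M. Păun, *Bergman kernels and subadjunction*, arXiv:1002.4145.

[CP19] F. Campana, M. Păun, *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS 129 (2019), 1–49.

[Dem82] J.-P. Demailly, *Estimations $L^2$ pour l'opérateur $\bar\partial$ d'un fibré vectoriel holomorphe semi-positif au-dessus d'une variété kählérienne complète*, Ann. Sci. ÉNS 15 (1982), 457–511.

[DPPT24] S. Druel, J. V. Pereira, B. Pym, F. Touzet, *Numerically flat foliations and holomorphic Poisson geometry*, arXiv:2411.08806.

[DPPT26] S. Druel, J. V. Pereira, B. Pym, F. Touzet, *Bondal's conjecture in dimension five*, arXiv:2606.03424.

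[Dru17a] S. Druel, *On foliations with nef anti-canonical bundle*, Trans. Amer. Math. Soc. 369 (2017), 7765–7787.

[Dru17b] S. Druel, *Some remarks on regular foliations with numerically trivial canonical class*, Épijournal Géom. Algébrique 1 (2017), Art. 4.

[Dru21] S. Druel, *Codimension 1 foliations with numerically trivial canonical class on singular spaces*, Duke Math. J. 170 (2021), 95–203.

[Fal80] G. Faltings, *A contribution to the theory of formal meromorphic functions*, Nagoya Math. J. 77 (1980), 99–106.

[Gro91] M. Gromov, *Kähler hyperbolicity and $L_2$-Hodge theory*, J. Differential Geom. 33 (1991), 263–292.

[LPT18] F. Loray, J. V. Pereira, F. Touzet, *Singular foliations with trivial canonical class*, Invent. Math. 213 (2018), 1327–1380.

[Mal76] B. Malgrange, *Frobenius avec singularités, I. Codimension un*, Publ. Math. IHÉS 46 (1976), 163–173.

[Ou21] W. Ou, *Foliations whose first Chern class is nef*, arXiv:2105.10309.

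[Siu74] Y.-T. Siu, *Techniques of Extension of Analytic Objects*, Marcel Dekker, 1974.
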